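# Integrality of mirror maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mirror map of every Batyrev–Borisov family of Calabi–Yau complete intersections has integer coefficients. This was conjectured by Batyrev and van Straten, and we prove the stronger form proposed by Bleau and Sheridan. We prove their positivity conjecture for all nef-partitions by an explicit counting formula, and show that it fails for more general data. We then prove integrality of the mirror map for Calabi–Yau complete intersections of nef divisors in an arbitrary smooth projective variety. We also show that the regularized quantum period of every Fano manifold satisfies the Dwork congruences.

## 1. Introduction

Genus-zero mirror symmetry has two ingredients: the Yukawa couplings in algebraic coordinates, and the mirror map, which converts them into curve counts. For toric complete intersections, Batyrev and Materov [BM] expressed the couplings as toric residues and conjectured their expansions. Karu [K] and Szenes–Vergne [SV] proved that conjecture. This paper concerns the mirror map, whose integrality was conjectured in [BvS, Conjecture 6.3.4].

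### 1.1. Toric mirror maps

Let $B=B_1\sqcup\dots\sqcup B_r$ be a finite set, and let $v_b\in\mathbb Z^d$ for $b\in B$. Put
$$\Delta_i=\operatorname{conv}(\{0\}\cup\{v_b:b\in B_i\}),\qquad \Delta=\Delta_1+\dots+\Delta_r .$$
Following [BS], call these data *Fano* if $0$ is the unique interior lattice point of $\Delta$. Nef-partitions, for which $\Delta$ is reflexive, are examples.

For $k\in\mathbb Z^B$ write $V(k)=\sum k_bv_b$ and $|k|_l=\sum_{b\in B_l}k_b$. Let $K=\ker V$ and $K_0=K\cap\mathbb N^B$. Fix $i$ and $j\in B_i$, and let
$$K_j=\{k\in K:\ k_j<0,\ \ k_b\ge0\text{ for }b\ne j,\ \ |k|_i\ge0\}.$$
With $H_n=1+\frac12+\dots+\frac1n$, define
$$\phi_0=\sum_{k\in K_0}\frac{\prod_l|k|_l!}{\prod_bk_b!}\,z^k,\qquad 
\phi_j=\sum_{k\in K_0}\frac{\prod_l|k|_l!}{\prod_bk_b!}\,(H_{|k|_i}-H_{k_j})\,z^k,$$
$$\tau_j=\sum_{k\in K_j}(-1)^{k_j+1}(-k_j-1)!\,\frac{\prod_l|k|_l!}{\prod_{b\ne j}k_b!}\,z^k .$$
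The *naive* and *true* mirror maps are given by
$$\psi_j^{\rm n}=\exp(\phi_j/\phi_0),\qquad \psi_j^{\rm t}=\exp\big((\phi_j+\tau_j)/\phi_0\big).$$

The Batyrev–van Straten conjecture asserts that, for nef-partitions, the products $\prod_j(\psi^{\rm t}_j)^{k_j}$ with $k\in K$ have integer coefficients (see [GHHPS, §1.1]). Bleau and Sheridan [BS, §1.2] conjecture that, for all Fano data, each $\psi_j^{\rm n}$ and $\psi_j^{\rm t}$ has integer coefficients and $\log\psi^{\rm n}_j$ has nonnegative coefficients.

**Theorem A.** *For all Fano data and all $j$, the series $\psi_j^{\rm n}$ and $\psi_j^{\rm t}$ have integer coefficients.*

To state the positivity result, fix a total order on $B$. A *multiword* is a tuple $u=(u_1,\dots,u_r)$, where $u_l$ is a possibly empty word in the alphabet $B_l$. Its *content* $k(u)\in\mathbb N^B$ counts its letters, and $V(u)=V(k(u))$. Let $\operatorname{inv}(u)$ be the total number of inversions in the words $u_l$. Concatenation and prefixes are defined componentwise, and a word in $B_i$ is regarded as a multiword with the other components empty. Call $u$ *minimal* if no proper prefix $u'$ has $V(u')=V(u)$.

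**Theorem B.** *(1) Suppose that the data are Fano, and that $r=1$ or $\Delta$ is reflexive. Then*
$$\psi^{\rm n}_j=\prod_{k\in K_0\setminus 0}(1-z^k)^{-a_k}.$$
*Here $a_k$ is the number of pairs $(w,u)$ such that $w$ is a nonempty word in $B_i\setminus\{j\}$, $u$ is a minimal multiword, $k(wu)=k$, and $\operatorname{inv}(wu)\equiv1$ modulo the length of $w$. In particular, $\log\psi_j^{\rm n}$ has nonnegative coefficients.*

*(2) There are Fano data for which both $\log\psi^{\rm n}_j$ and $\psi^{\rm n}_j$ have a negative coefficient.*

For the quintic in degree one, the words $w$ of lengths $1,2,3,4$ contribute $96+36+16+6=154$. This is the familiar first coefficient of $\psi^{\rm n}_j$.

### 1.2. Arbitrary ambient varieties

Let $X$ be a smooth complex projective variety. Let $L_1,\dots,L_r$ be nef line bundles whose tensor product is $K_X^{-1}$, and put $\ell_i=c_1(L_i)$. Let $M_X$ be the monoid of classes in $H_2(X;\mathbb Z)/\text{torsion}$ that lie in the closed cone of curves. Write $c(\beta)=-K_X\cdot\beta$.

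Let $\psi$ be the cotangent line class on $\overline{\mathcal M}_{0,1}(X,\beta)$. The coefficients of the small $J$-function are $J_0=1$ and
$$J_\beta=\operatorname{ev}_*\frac{[\overline{\mathcal M}_{0,1}(X,\beta)]^{\rm vir}}{h(h-\psi)}\qquad(\beta\neq0).$$
Define
$$I=\sum_{\beta\in M_X}Q^\beta J_\beta\prod_{i=1}^r\prod_{s=1}^{\ell_i\cdot\beta}(\ell_i+sh)=I_0+\frac{I_1}{h}+\cdots, \tag{1}$$
where $I_n$ has coefficients in $H^{2n}(X;\mathbb Q)$. The substitution
$$Q^\delta\longmapsto Q^\delta\exp(\delta\cdot I_1/I_0)\tag{2}$$
is the mirror map that the quantum Lefschetz theorem [CG] attaches to a Calabi–Yau complete intersection of type $(L_1,\dots,L_r)$.

**Theorem C.** *The series $I_0$ has integer coefficients, and*
$$I_1/I_0=-\sum_{\beta\ne0}a_\beta\log(1-Q^\beta),$$
*where each $a_\beta$ is the first Chern class of a line bundle on $X$. In particular, the mirror map (2) and its inverse have integer coefficients.*

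No group action, mirror construction or formula for $J_\beta$ is assumed. The theorem covers the Grassmannian families of [BCKS], complete intersections in every $G/P$, and anticanonical hypersurfaces in every Fano manifold. It does not contain Theorem A, whose ambient varieties are usually singular.

For Fano $X$, the *regularized quantum period* [CCGGK] is
$$G(t)=\sum_{n\ge 0}p_nt^n=1+\sum_{c(\beta)\ge2}c(\beta)!\,\big\langle\psi^{c(\beta)-2}[\mathrm{pt}]\big\rangle_{0,1,\beta}\,t^{c(\beta)} .$$
Write $G_{<N}(t)=\sum_{n<N}p_nt^n$.

**Theorem D.** *For every Fano manifold, $G\in\mathbb Z[[t]]$. For every prime $p$ and every $s\ge1$,*
$$\frac{G(t)}{G(t^p)}\equiv\frac{G_{<p^s}(t)}{G_{<p^{s-1}}(t^p)}\pmod{p^s}.$$

### 1.3. Earlier results

- Lian–Yau [LY], Zudilin [Z], Krattenthaler–Rivoal [KR1] and Delaygue [D] proved integrality theorems by Dwork's $p$-adic method. Delaygue's criterion gives integrality of $\psi_j^{\rm n}$ when $K_0$ is a free monoid [BS].
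- Crystalline methods give integrality away from finitely many primes for certain families [KSV, BV].
- Ganatra, Hanlon, Hicks, Pomerleano and Sheridan [GHHPS] proved the Batyrev–van Straten conjecture for reflexive simplices satisfying a smoothness condition, using homological mirror symmetry.
- Jockers and Mayr [JM] proposed that quantum K-theory explains integrality. Following them, Schug's thesis proves the analogue of the result of [GHHPS] for a broad class of toric complete intersections. I know this thesis only through its description in [BS]. Theorem A overlaps with it for those families.
- Positivity was known when $K$ has rank one [KR2, BS].
- Integrality of regularized quantum periods was known under additional hypotheses [Ma, Jo]. The Dwork congruences were known for periods of integral Laurent polynomials whose Newton polytope has $0$ as its only interior lattice point [MV]. So Theorem D was known for Fano manifolds with such a mirror.

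I know of no earlier integrality theorem for mirror maps with a general non-toric ambient variety.

### 1.4. Method

We deform the logarithm $g(z)$ of the mirror map to a series whose coefficients are rational functions of $q$ with integral expansions at $q=0$. The residue of this series at a primitive $m$-th root of unity is $g(z^m)/m$. Partial fractions then identify the exponents in the product expansion of $e^g$ with Taylor coefficients at $q=0$.

The idea of using K-theory is due to [JM]. Evaluation of $q$-factorial ratios at roots of unity is a known source of congruences [ABDJ, GZ]. The proofs of Theorems A and B are elementary and self-contained. Theorems C and D use the Riemann–Roch theorem of Givental and Tonita [GT], stated in §5.

## 2. An integrality criterion

Throughout, $\zeta$ denotes a root of unity and $m$ its order. For a rational function $f$ with at most a simple pole at $\zeta$, put
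$$\operatorname{res}_\zeta f=\lim_{q\to\zeta}(1-q/\zeta)f(q).$$

Let $M$ be a submonoid of a lattice that admits an additive map to $\mathbb N$ with finite fibres. Let $g=\sum_{k\in M\setminus0}g_kz^k$ have coefficients in a finite-dimensional complex vector space, and put $g_k=0$ for $k\notin M$. We write $g(z^m)=\sum g_kz^{mk}$. Möbius inversion gives
$$g=-\sum_{k\ne0}a_k\log(1-z^k),\qquad a_k=\sum_{m\ge1}\frac{\mu(m)}m\,g_{k/m}.$$
We call the $a_k$ the *exponents* of $g$. If they are integers, then $e^g=\prod(1-z^k)^{-a_k}$ has integer coefficients.

**Lemma 1.** *Let $\Gamma=\sum_{k\ne0}\Gamma_k(q)z^k$, where each $\Gamma_k$ is rational and its poles in $\mathbb C^*$ are simple and lie at roots of unity. Suppose that $\operatorname{res}_\zeta\Gamma=\frac1m g(z^m)$ for every $\zeta$. Then $a_k$ is the coefficient of $q^N$ in the expansion of $\Gamma_k$ at $0$, for every sufficiently large $N$ that is prime to all $m$ with $k/m\in M$.*

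*Proof.* The difference $\Gamma_k-\sum_\zeta(\operatorname{res}_\zeta\Gamma_k)/(1-q/\zeta)$ is a Laurent polynomial. For large $N$, the coefficient of $q^N$ in $\Gamma_k$ is therefore
$$\sum_m\frac{g_{k/m}}m\sum_{\zeta\text{ of order }m}\zeta^{-N}.$$
The inner sum equals $\mu(m)$ when $\gcd(N,m)=1$. ∎

Let $R=\bigoplus_{n\ge0}R_n$ be a finite-dimensional commutative graded algebra with $R_0=\mathbb C$. Give $h$ degree $1$. Let $\mathcal R_{\ge e}\subset R((h))$ consist of the series all of whose terms have total degree at least $e$.

**Proposition 2.** *Let $\Lambda\subset R_1$ be an additive subgroup. Consider series*
$$I=\sum_n I_nh^{-n},\quad I_n\in R_n[[M]],\qquad\quad \widehat I=\sum_n\widehat I_n,\quad \widehat I_n\in(R_n\otimes\mathbb C(q))[[M]],$$
*both with $z^0$-coefficient $1$. Suppose that:*

*(a) The coefficients of $\widehat I$ have no poles in $\mathbb C^*$ other than roots of unity. The expansions of $\widehat I_0$ and $\widehat I_1$ at $q=0$ have coefficients in $\mathbb Z$ and $\Lambda$ respectively.*

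*(b) For every $\zeta$ there is $A_\zeta\in\mathbb C[[M]]$ such that, coefficientwise in $z$,*
$$\widehat I\,\big|_{q=\zeta e^{-h/m}}\equiv A_\zeta(z)\,I(z^m)\pmod{\mathcal R_{\ge1}}.$$

*Then the exponents of $I_1/I_0$ lie in $\Lambda$. Moreover, $\widehat I_0$ is regular at each $\zeta$, and*
$$\widehat I_0\big|_{q=\zeta}=A_\zeta(z)I_0(z^m).\tag{3}$$

*Proof.* The $R_0$-component of (b) gives regularity and (3). In particular, $A_\zeta$ has constant term $1$. The $R_1$-component says that $\widehat I_1-A_\zeta(z)I_1(z^m)/h$ is regular at $h=0$. Since $1-q/\zeta=h/m+\cdots$, we get
$$\operatorname{res}_\zeta\widehat I_1=\tfrac1mA_\zeta(z)I_1(z^m).$$
The factor $A_\zeta$ cancels in the residue of $\Gamma=\widehat I_1/\widehat I_0$, so Lemma 1 applies with $g=I_1/I_0$. By (a), the expansion of $\Gamma$ at $q=0$ has coefficients in $\Lambda$. ∎

For all $n\in\mathbb Z$, define $P_n(x)$ and $\pi_n(x)$ by $P_0=\pi_0=1$ and
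$$P_n(x)/P_{n-1}(x)=1-e^{-x}q^n,\qquad \pi_n(x)/\pi_{n-1}(x)=x+nh .$$
For $n\ge0$ write $(q)_n=\prod_{s=1}^n(1-q^s)$.

**Lemma 3.** *Let $q=\zeta e^{-h/m}$, and write $n=mn'+n''$ with $0\le n''<m$. Then*
$$P_n(x)=m^{n'}(\zeta)_{n''}\,\pi_{n'}(x)\,\epsilon_n,$$
*where $\epsilon_n\in\mathbb C[[x,h]]$ has constant term $1$.*

*Proof.* The claim holds for $n=0$, so it suffices to compare $n-1$ with $n$. If $m\nmid n$, the new factor $1-e^{-x}q^n$ is a unit with constant term $1-\zeta^{n''}$. If $m\mid n$, the new factor is $1-e^{-x-n'h}$. This is $x+n'h$ times a unit with constant term $1$, and $(\zeta)_{m-1}=m$ accounts for the extra power of $m$. ∎

## 3. Proof of Theorem A

The Fano hypothesis enters only through the following lemma.

**Lemma 4.** *Let $k=mk'+k''\in K$, where $k'\in\mathbb Z^B$, $k''\in\mathbb N^B$ and $|k''|_l<m$ for all $l$. Then $k',k''\in K$.*

*Proof.* The lattice point $-V(k')=V(k'')/m$ lies in $(1-\frac1m)\Delta$. It is therefore interior to $\Delta$, so it is $0$. ∎

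Let $M=K_0$ for the naive map, and $M=K_0\cup K_j$ for the true map. Both are monoids, and $k\mapsto|k|_i+\sum_{b\ne j}k_b$ maps them to $\mathbb N$ with finite fibres. Take $R=\mathbb C[x]/(x^2)$ and $\Lambda=\mathbb Zx$. For $k\in M$ put
$$c_k=\frac{\pi_{|k|_i}(x)}{\pi_{k_j}(x)}\cdot\frac{\prod_{l\ne i}\pi_{|k|_l}(0)}{\prod_{b\ne j}\pi_{k_b}(0)},\qquad 
C_k=\frac{P_{|k|_i}(x)}{P_{k_j}(x)}\cdot\frac{\prod_{l\ne i}P_{|k|_l}(0)}{\prod_{b\ne j}P_{k_b}(0)} .$$
Set $I=\sum c_kz^k$ and $\widehat I=\sum C_kz^k$.

The first fraction in $c_k$ is the polynomial $\prod_{k_j<s\le|k|_i}(x+sh)$, and $c_k$ is homogeneous of degree $0$. If $k_j<0$, this polynomial contains the factor $x$. Expanding to first order in $x$ gives $I_0=\phi_0$. It also gives $I_1=x\phi_j$ in the naive case and $I_1=x(\phi_j+\tau_j)$ in the true case.

Each $C_k$ is an integer polynomial in $e^{-x}$ and $q^{\pm1}$, divided by a product of factors $1-q^s$ with $s\geq 1$. So condition (a) of Proposition 2 holds.

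To check (b), write $k=mk'+k''$ with $0\le k''_b<m$ for all $b$, and apply Lemma 3 to every factor of $C_k$. Up to a unit of $\mathbb C[[x,h]]$, the result is a homogeneous element of $\mathbb C[x,h^{\pm1}]$ of degree
$$\sum_l\lfloor|k|_l/m\rfloor-\sum_b\lfloor k_b/m\rfloor=\sum_l\lfloor|k''|_l/m\rfloor .$$
Hence $C_k\in\mathcal R_{\ge1}$ unless $|k''|_l<m$ for all $l$.

Suppose that $|k''|_l<m$ for all $l$. Then $k',k''\in K$ by Lemma 4, and $|k'|_l=\lfloor|k|_l/m\rfloor\ge0$. Thus $k'\in M$ and $k''\in K_0$. The powers of $m$ in Lemma 3 cancel, leaving
$$C_k\equiv c_{k'}\,\frac{\prod_l(\zeta)_{|k''|_l}}{\prod_b(\zeta)_{k''_b}}\pmod{\mathcal R_{\ge1}} .$$
Conversely, every pair $k'\in M$, $k''\in K_0$ with all $|k''|_l<m$ arises from exactly one $k\in M$. So (b) holds with
$$A_\zeta=\sum_{\substack{k''\in K_0\\ |k''|_l<m\ \forall l}}\frac{\prod_l(\zeta)_{|k''|_l}}{\prod_b(\zeta)_{k''_b}}\,z^{k''}.$$
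By Proposition 2, both $\phi_j/\phi_0$ and $(\phi_j+\tau_j)/\phi_0$ have integer exponents. ∎

## 4. Proof of Theorem B

### 4.1. Factorization of multiwords

**Lemma 5.** *If $r=1$ or $\Delta$ is reflexive, every multiword factors uniquely as $u=u'u''$ with $u'$ minimal and $V(u'')=0$.*

*Proof.* It suffices to show that the prefixes $y$ of $u$ with $V(y)=V(u)$ have a least element. That element is then the only minimal one among them.

Take two such prefixes and write them as $yy_1$ and $yy_2$, where $y$ is their greatest common prefix. Then $V(y_1)=V(y_2)=:v$, and no block $B_l$ is used by both $y_1$ and $y_2$. We claim that $v=0$. This gives $V(y)=V(u)$ and proves the lemma.

If $r=1$, one of $y_1,y_2$ is empty, so $v=0$.

Suppose that $\Delta$ is reflexive, and let $\nu$ be a primitive inner facet normal. The numbers $\min_{\Delta_l}\nu$ are nonpositive integers with sum $-1$. Hence $\nu(v_b)\ge0$ for all $b$ outside a single block. One of $y_1,y_2$ avoids that block, so $\nu(v)\ge0$. This holds for every facet of the bounded polytope $\Delta$, and therefore $v=0$. ∎

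### 4.2. Proof of (1)

For a series indexed by $\mathbb N^B$, let $\operatorname{CT}$ retain the terms indexed by $K_0$. Put $s_l=\sum_{b\in B_l}z_b$. Then
$$\phi_0=\operatorname{CT}\frac1{\prod_l(1-s_l)},\qquad 
\phi_j=\operatorname{CT}\frac{-\log(1-s_i+z_j)}{\prod_l(1-s_l)}. \tag{4}$$
The first identity is the multinomial theorem. For the second, put $L=|k|_i$ and $\kappa=k_j$. Among multiwords of content $k$, the proportion whose $i$-th word starts with $n$ letters different from $j$ is $\binom{L-n}{\kappa}/\binom L\kappa$. So we need
$$\sum_{n=1}^{L-\kappa}\frac1n\binom{L-n}\kappa=\binom L\kappa(H_L-H_\kappa).$$
This follows by differentiating the coefficient of $y^{L-\kappa}$ in $(1-y)^{-\sigma-1}$ with respect to $\sigma$ at $\sigma=\kappa$.

Now introduce variables $Z_b$ with $Z_bZ_{b'}=qZ_{b'}Z_b$ when $b>b'$ lie in the same block. Variables in different blocks commute. Let $Z^k$ be the monomial written in increasing order. The product of the letters of a multiword $u$ is then $q^{\operatorname{inv}(u)}Z^{k(u)}$.

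Put $S_l=\sum_{b\in B_l}Z_b$ and $T=S_i-Z_j$, and define
$$W_0=\operatorname{CT}\prod_l(1-S_l)^{-1},\qquad 
W_1=\operatorname{CT}\Big(\sum_{n\ge1}\frac{T^n}{1-q^n}\prod_l(1-S_l)^{-1}\Big).$$
The product $\prod_l(1-S_l)^{-1}$ is the sum of all multiwords. Lemma 5 therefore gives $W_1=\Gamma W_0$, where
$$\Gamma=\sum_{(w,u)}\frac{q^{\operatorname{inv}(wu)}}{1-q^{\operatorname{length}(w)}}\,Z^{k(wu)}. \tag{5}$$
The sum is over nonempty words $w$ in $B_i\setminus\{j\}$ and minimal multiwords $u$ with $V(wu)=0$.

Specialize the algebra at $q=\zeta$. The elements $Z_b^m$ become central. The $q$-binomial theorem gives $S_l^m=\sum_{b\in B_l}Z_b^m$, and likewise for $T$. Hence
$$\prod_l(1-S_l)^{-1}=\prod_l(1-S_l^m)^{-1}\cdot E,\qquad E=\prod_l(1+S_l+\dots+S_l^{m-1}).$$
Every monomial $Z^{k''}$ of $E$ has $|k''|_l<m$ for all $l$. By Lemma 4, any commutative series $f$ satisfies
$$\operatorname{CT}\big(f(Z^m)E\big)=(\operatorname{CT}f)(Z^m)\operatorname{CT}E .$$
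Also, $\operatorname{res}_\zeta(1-q^n)^{-1}$ is $1/n$ if $m\mid n$, and is $0$ otherwise. So (4) gives
$$W_0|_{q=\zeta}=\phi_0(Z^m)\operatorname{CT}E,\qquad \operatorname{res}_\zeta W_1=\tfrac1m\phi_j(Z^m)\operatorname{CT}E .$$
The series $\operatorname{CT}E$ has constant term $1$ and is invertible. Thus $\operatorname{res}_\zeta\Gamma=\frac1m(\phi_j/\phi_0)(Z^m)$.

Lemma 1 concerns only the individual coefficients $\Gamma_k(q)$, so it applies here. Choose a large $N\equiv1\pmod{(\sum_bk_b)!}$. By (5), the coefficient of $q^N$ in $\Gamma_k$ is the number of pairs described in the theorem. ∎

### 4.3. Proof of (2)

Let $\mathbb Z^8$ have basis $e,f,x_1,y_1,x_2,y_2,x_3,y_3$. Take the four blocks of vectors
$$(x_l,\ y_l,\ e-x_l-y_l)\quad(l=1,2,3),\qquad(-e,\ f,\ -f).$$
They generate $\mathbb Z^8$ and satisfy a strictly positive linear relation, so $0$ is interior to $\Delta$.

An interior lattice point is a nonnegative combination of these vectors in which the coefficients of each block sum to less than $1$. Its $x_l$-, $y_l$- and $f$-coordinates are integers in $(-1,1)$, so they vanish. For $l\le3$, the three coefficients of block $l$ are then equal, and hence less than $1/3$. So the $e$-coordinate also lies in $(-1,1)$ and vanishes. The data are therefore Fano.

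The monoid $K_0\cong\mathbb N^4$ consists of the vectors with entries $(n_l,n_l,n_l)$ in block $l\le3$ and $(n_1+n_2+n_3,n_4,n_4)$ in block $4$. Write $z^k=\prod t_l^{n_l}$, and let $j$ be the index of $f$. Work modulo $(t_1^2,t_2^2,t_3^2,t_4)$, and let $\sigma_n$ be the elementary symmetric functions of $6t_1,6t_2,6t_3$. Then
$$\phi_0=1+\sigma_1+\sigma_2+\sigma_3,\qquad \phi_j=\sigma_1+\tfrac32\sigma_2+\tfrac{11}6\sigma_3 .$$
Using $\sigma_1^2=2\sigma_2$ and $\sigma_1\sigma_2=3\sigma_3$, we obtain
$$\log\psi_j^{\rm n}=\sigma_1-\tfrac12\sigma_2+\tfrac13\sigma_3,\qquad \psi_j^{\rm n}=1+\sigma_1+\tfrac12\sigma_2-\tfrac16\sigma_3 .$$
The coefficient of $t_1t_2$ in $\log\psi_j^{\rm n}$ is $-18$, and that of $t_1t_2t_3$ in $\psi_j^{\rm n}$ is $-36$. ∎

## 5. Quantum K-theory at roots of unity

Let $X$ be smooth and projective with $-K_X$ nef. Take $R_n=H^{2n}(X;\mathbb C)$ and $M=M_X$, graded by an ample class. The virtual dimension of $\overline{\mathcal M}_{0,n}(X,\beta)$ is $\dim X-3+c(\beta)+n$. It follows that $J_\beta$ is homogeneous of degree $-c(\beta)$. For $\beta\ne0$ it involves only the powers $h^{-2},h^{-3},\dots$.

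Let $\mathcal O^{\rm vir}$ be the virtual structure sheaf of $\overline{\mathcal M}_{0,1}(X,\beta)$, and let $\mathbb L$ be the cotangent line. The small K-theoretic $J$-function is $\mathcal J=\sum\mathcal J_\beta Q^\beta$, where
$$\mathcal J_0=1-q,\qquad \mathcal J_\beta=\sum_{n\ge0}q^n\operatorname{ch}\operatorname{ev}_*(\mathcal O^{\rm vir}\otimes\mathbb L^n)\quad(\beta\ne0).\tag{6}$$
Put $F_\beta=\mathcal J_\beta/(1-q)$.

The next result is the analogue of Lemma 3 for $X$. The case $\zeta=1$ is the confluence theorem of Milanov and Roquefeuil [MR].

**Theorem 6.** *For every $\zeta$ there is a function $\rho:M\to\mathbb C$, and there are decompositions*
$$F_\beta(\zeta e^{-h/m})=\sum_{\substack{\beta',\beta''\in M\\ m\beta'+\beta''=\beta}}F_{\beta',\beta''},$$
*such that*
$$F_{\beta',\beta''}\equiv m^{-c(\beta')}\rho(\beta'')J_{\beta'}\pmod{\mathcal R_{\ge1-c(\beta')}} .$$
*For $\zeta=1$ one can take $\rho(0)=1$ and $\rho=0$ elsewhere.*

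### 5.1. The theorem of Givental and Tonita

Label the marked points $0,\dots,n$. For $v_1,\dots,v_n\in R[[h]]$, define the correlators of "fake" quantum K-theory by
$$\langle v_1,\dots,v_n\rangle_\beta=\frac1{\operatorname{td}X}\operatorname{ev}_{0*}\left(\frac{\operatorname{td}(T^{\rm vir})\prod_{a=1}^n(\operatorname{ev}_a^*v_a)|_{h=-\psi_a}}{1-e^{\psi_0-h}}\cap[\overline{\mathcal M}_{0,n+1}(X,\beta)]^{\rm vir}\right).$$
They are zero when the moduli space is empty, and we extend them linearly in $Q$. As functions of $q=e^{-h}$, they are polynomials in $(1-q)^{-1}$ without constant term.

Let $\Psi^m$ be the Adams operation, extended by $h\mapsto mh$ and $Q^\beta\mapsto Q^{m\beta}$. It multiplies a homogeneous element of $R((h))$ of degree $e$ by $m^e$.

We use the following results of [GT]. Statements (K2) and (K3) are its main theorem, the adelic characterization, applied to the small $J$-function and written in terms of Chern characters. See also [Gi, §3]. Our $\zeta$ is their $\zeta^{-1}$.

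**(K1)** For $\beta\ne0$, $\mathcal J_\beta$ is a rational function of $q$. It vanishes at $\infty$ and has poles only at roots of unity.

**(K2)** The expansion of $\mathcal J$ at $q=1$ lies on the cone of the fake theory. That is, for some $\mathbf t=\sum_{\beta\ne0}\mathbf t_\beta Q^\beta$ with $\mathbf t_\beta\in R[[h]]$,
$$\mathcal J(e^{-h})=1-e^{-h}+\mathbf t+\sum_{n,\beta}\frac{Q^\beta}{n!}\langle\mathbf t,\dots,\mathbf t\rangle_\beta ,$$
where $\mathbf t$ is inserted $n$ times.

Choose a homogeneous basis $\gamma_0=1,\gamma_1,\gamma_2,\dots$ of $R$. Differentiating the right side with respect to $\mathbf t$ gives the tangent vectors
$$U_a=\gamma_a+\sum_{n,\beta}\frac{Q^\beta}{n!}\langle\gamma_a,\mathbf t,\dots,\mathbf t\rangle_\beta .$$
The cone is overruled, so its tangent space at this point is a free $\mathbb C[[h]][[M]]$-module, which reduces to $R[[h]]$ at $Q=0$. Since $U_a|_{Q=0}=\gamma_a$, the $U_a$ form a basis of it.

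**(K3)** For $m>1$, the expansion of $\mathcal J$ at $\zeta$ lies in the Adams transform of this tangent space, multiplied by a factor $\nabla_\zeta$. That is, there are $\rho_a\in\mathbb C[[h]][[M]]$ with
$$\mathcal J(\zeta e^{-h/m})=\nabla_\zeta\sum_a\rho_a\,\Psi^m(U_a).$$
Here $\nabla_\zeta$ is the Euler–Maclaurin expansion of
$$\exp\sum_{k\ge1}\left(\frac{\Psi^k(T_X^*)}{k(1-\zeta^ke^{-kh/m})}-\frac{\Psi^{km}(T_X^*)}{k(1-e^{-kmh})}\right).$$

The first summand has a pole at $h=0$ only when $k=mk'$. Its polar part is then $\Psi^{mk'}(T_X^*)/(mk'^2h)$, which cancels the polar part of the second summand with index $k'$. So $\nabla_\zeta\in R[[h]]$. This is the only property of $\nabla_\zeta$ that we need.

### 5.2. Proof of Theorem 6

If $v_a\in\mathcal R_{\ge e_a}$, the virtual dimension formula gives
$$\langle v_1,\dots,v_n\rangle_\beta\in\mathcal R_{\ge\,1-c(\beta)+\sum(e_a-1)}.\tag{7}$$
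The part of lowest degree is computed by replacing the Todd classes by $1$ and $1-e^{\psi_0-h}$ by $h-\psi_0$. For $\beta\ne0$ this gives
$$\langle\ \rangle_\beta\equiv hJ_\beta\pmod{\mathcal R_{\ge2-c(\beta)}},\qquad\langle1\rangle_\beta\equiv J_\beta\pmod{\mathcal R_{\ge1-c(\beta)}},\tag{8}$$
where the second congruence uses the string equation.

The main point is the estimate
$$\mathbf t_\delta\in\mathcal R_{\ge2-c(\delta)}\qquad\text{for all }\delta\ne0.\tag{9}$$

**Step 1: consequences of (9).** Suppose that (9) holds for all $\delta$ whose ample degree is at most that of $\beta'$. Consider a term in the coefficient $U_{a,\beta'}$ of $Q^{\beta'}$ in $U_a$ that has $n$ insertions of $\mathbf t$. By (7), its degree is at least $\deg\gamma_a-c(\beta')+n$. Together with (8), this gives
$$U_{0,\beta'}\equiv J_{\beta'},\qquad U_{a,\beta'}\equiv0\quad(a\ne0)\qquad\pmod{\mathcal R_{\ge1-c(\beta')}}.$$

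Let $m>1$. By (K3), $\mathcal J_\beta(\zeta e^{-h/m})$ is a sum of terms indexed by the decompositions $m\beta'+\beta''=\beta$. Under our assumption on $\beta'$, the corresponding term satisfies
$$\nabla_\zeta\sum_a\rho_{a,\beta''}\Psi^m(U_{a,\beta'})\equiv m^{-c(\beta')}\tilde\rho(\beta'')J_{\beta'}\pmod{\mathcal R_{\ge1-c(\beta')}},\tag{10}$$
where $\tilde\rho(\beta'')\in\mathbb C$ is the degree-zero part of $\nabla_\zeta\,\rho_{0,\beta''}$.

**Step 2: proof of (9).** We use induction on the ample degree of $\delta$. If $c(\delta)\ge2$, there is nothing to prove, because $R[[h]]\subset\mathcal R_{\ge0}$.

Suppose that $c(\delta)\le1$. By (K1), $\mathcal J_\delta$ is the sum of its polar parts. By (K2), $\mathbf t_\delta$ is its regular part at $q=1$. So $\mathbf t_\delta$ is the sum of the polar parts of $\mathcal J_\delta$ at the roots of unity $\zeta\ne1$, re-expanded at $q=1$.

Fix such a $\zeta$, and let $m\beta'+\beta''=\delta$. Since $m\ge2$, the class $\beta'$ has smaller ample degree than $\delta$, so (10) applies. Since $-K_X$ is nef, we have $m\,c(\beta')\le c(\delta)\le1$, and hence $c(\beta')=0$. Thus, modulo $\mathcal R_{\ge1}$, the series $\mathcal J_\delta(\zeta e^{-h/m})$ is a linear combination of classes $J_{\beta'}$ of degree $0$.

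In an element of $\mathcal R_{\ge1}$, the coefficients of negative powers of $h$ lie in $\bigoplus_{n\ge2}R_n$. The same holds for each of these $J_{\beta'}$, because it has degree $0$ and no $h^{-1}$ term. So the polar part of $\mathcal J_\delta$ at $\zeta$ takes values in $\bigoplus_{n\ge2}R_n$. Summing over $\zeta\neq1$ gives $\mathbf t_\delta\in\mathcal R_{\ge2}$, which proves (9).

**Step 3: conclusion.** For $m>1$, (10) now holds for all $\beta'$. Divide it by the unit $1-\zeta e^{-h/m}$ and put $\rho=\tilde\rho/(1-\zeta)$.

For $m=1$, (K2) and (7)–(9) give $\mathcal J_\beta(e^{-h})\equiv hJ_\beta$ modulo $\mathcal R_{\ge2-c(\beta)}$. Divide by $1-e^{-h}$. ∎

## 6. Proofs of Theorems C and D

**Proof of Theorem C.** We apply Proposition 2, with $z=Q$, to the series $I$ of (1) and to
$$\widehat I=\sum_\beta Q^\beta F_\beta(q)\prod_{i=1}^rP_{\ell_i\cdot\beta}(\ell_i).$$
Let $\Lambda\subset H^2(X;\mathbb C)$ be the group of first Chern classes of line bundles.

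By (6) and the identity $e^{-\ell_i}=\operatorname{ch}L_i^{-1}$, every Taylor coefficient of $\widehat I$ at $q=0$ is the Chern character of an integer combination of coherent sheaves on $X$. Its $R_0$-component is the rank, which is an integer. Its $R_1$-component is the first Chern class of the determinant, which lies in $\Lambda$. Together with (K1), this proves condition (a).

For (b), decompose $F_\beta$ as in Theorem 6, and consider the term with $\beta=m\beta'+\beta''$. We have $F_{\beta',\beta''}\in\mathcal R_{\ge-c(\beta')}$. By Lemma 3, all terms of $\prod_iP_{\ell_i\cdot\beta}(\ell_i)$ have degree at least
$$\sum_i\lfloor\ell_i\cdot\beta/m\rfloor=c(\beta')+\sum_i\lfloor\ell_i\cdot\beta''/m\rfloor .$$
The $\ell_i$ are nef, so the last summands are nonnegative. The contribution of $(\beta',\beta'')$ therefore lies in $\mathcal R_{\ge1}$ unless $\ell_i\cdot\beta''<m$ for all $i$.

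In that remaining case, the factor $m^{c(\beta')}$ from Lemma 3 cancels the factor $m^{-c(\beta')}$ from Theorem 6. Modulo $\mathcal R_{\ge1}$, the contribution is
$$\rho(\beta'')\prod_i(\zeta)_{\ell_i\cdot\beta''}\cdot J_{\beta'}\prod_i\pi_{\ell_i\cdot\beta'}(\ell_i).$$
So (b) holds with
$$A_\zeta=\sum_{\ell_i\cdot\beta''<m\ \forall i}\rho(\beta'')\prod_i(\zeta)_{\ell_i\cdot\beta''}\,Q^{\beta''},\qquad A_1=1.\tag{11}$$
Proposition 2 shows that the exponents $a_\beta$ of $I_1/I_0$ lie in $\Lambda$.

The coefficients of $\widehat I_0$ are rational functions with no poles in $\mathbb C$ and with integral Taylor series. They therefore lie in $\mathbb Z[q]$. By (3), $I_0=\widehat I_0|_{q=1}$ has integer coefficients.

Finally, (2) sends $Q^\delta$ to $Q^\delta\prod_\beta(1-Q^\beta)^{-a_\beta\cdot\delta}$. This is an endomorphism of $\mathbb Z[[M]]$ that induces the identity on the associated graded ring. Hence it is an automorphism. ∎

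**Proof of Theorem D.** Take $r=1$ and $L_1=K_X^{-1}$, and substitute $Q^\beta=t^{c(\beta)}$. This is allowed because $-K_X$ is ample. Then $I_0$ becomes $G(t)$, and $\widehat I_0$ becomes a series $\Phi(t,q)\in\mathbb Z[q][[t]]$ with $\Phi(t,1)=G(t)$.

By (11), $A_\zeta(t)$ is a polynomial of degree less than $m$. So (3) gives, for every multiple $N$ of $m$,
$$\Phi(t,\zeta)=A_\zeta(t)G(t^m),\qquad\Phi_{<N}(t,\zeta)=A_\zeta(t)G_{<N/m}(t^m),\tag{12}$$
where $\Phi_{<N}$ is the truncation in the first variable. Consider
$$D(t,q)=\Phi(t,q)\,\Phi_{<p^{s-1}}(t^p,q^p)-\Phi(t^p,q^p)\,\Phi_{<p^s}(t,q).$$
Let $\zeta\ne1$ have order $m$ dividing $p^s$. Then $\zeta^p$ has order $m/p$. By (12), both products in $D(t,\zeta)$ equal
$$A_\zeta(t)\,A_{\zeta^p}(t^p)\,G(t^m)\,G_{<p^s/m}(t^m).$$
Thus every $t$-coefficient of $D$ is divisible in $\mathbb Z[q]$ by the monic polynomial $1+q+\dots+q^{p^s-1}$. Setting $q=1$ gives $D(t,1)\equiv0\pmod{p^s}$. Dividing by the unit $G(t^p)G_{<p^{s-1}}(t^p)$ of $\mathbb Z[[t]]$ proves the theorem. ∎
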